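\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cE}{\mathcal E}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1:}\quad}

\begin{document}

\title[Sharp Alexandrov theorem with bubbling]{Sharp Alexandrov theorem with bubbling and convergence of the volume preserving mean curvature flow in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a set in $\R^{n+1}$, $n\ge2$, whose mean curvature is close to a constant in $L^1$ is close to a union of disjoint equal balls, with optimal estimates for the perimeter and the distance. It follows that every flat solution of the volume preserving mean curvature flow converges to a fixed union of balls. The rate is $e^{-c\sqrt t}$ in $\R^3$ and $t^{-1/(n-2)}$ in higher dimensions, and it is exponential if the limiting balls do not touch. We construct smooth solutions which show that the first two rates are optimal. In particular, exponential convergence fails in general.
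\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the long-time behavior of the volume preserving mean curvature flow
\begin{equation}\label{flow}
V_t=\bar H_{E_t}-H_{E_t}\qquad\text{on }\pa E_t\subset\R^{n+1},
\end{equation}
where $V_t$ is the outer normal velocity and $\bar H_{E_t}$ is the average of the mean curvature. Convex and nearly spherical sets flow smoothly to a ball \cite{Hu,ES}, but other sets may become singular. We therefore work with flat flows, the global weak solutions constructed in \cite{MSS} by the scheme of \cite{ATW,LS}. The definition is recalled in Section 4.

Julin and Niinikoski \cite{JN} proved that for $n\le2$ a flat flow approaches a union of equal balls whose centers may depend on time. They left open the higher dimensions, the removal of the translations and the speed of convergence. In the plane the convergence is exponential \cite{JMPS}. In $\R^3$ this is known if the balls stay a positive distance apart \cite{JMOS}, in which case the flow is eventually smooth \cite{AJJ}. In higher dimensions there are convergence results for the time-discrete flow \cite{MPS} and for a diffuse interface model \cite{BMR}. Our first theorem answers the three questions. We write $\omega=|B_1|$ and $d_A=\dist(\cdot,A)$.

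\begin{theorem}\label{thmflow}
Let $n\ge2$ and let $(E_t)_{t\ge0}$ be a flat flow of \eqref{flow} starting from a bounded set of finite perimeter of volume $\omega$. There are a union $F$ of $N$ disjoint open balls of radius $N^{-1/(n+1)}$ and constants $c,C>0$, depending on the flow, such that $P(E_t)\to P(F)$ and, for $t\ge1$,
\[
|E_t\Delta F|\le C\rho(t),\qquad \operatorname*{ess\,sup}_{E_t\Delta F}d_{\pa F}\le C\rho(t)^{1/2},\qquad
\rho(t)=\begin{cases}e^{-c\sqrt t},&n=2,\\ t^{-1/(n-2)},&n\ge3.\end{cases}
\]
If no two of the balls are tangent, in particular if $N=1$, one may take $\rho(t)=e^{-ct}$.
\end{theorem}

\subsection*{Quantitative Alexandrov theorem}
Sets of finite perimeter with constant mean curvature are unions of equal balls, which may touch \cite{DM}. Quantitative versions that allow several balls were proved in \cite{CM} for the uniform deviation of the mean curvature, in \cite{JN} for the $L^n$-deviation with the exponent $(n+2)^{-3}$, and in \cite{Po} for a one-sided $L^1$-deviation. The optimal exponent is posed as an open problem in \cite{JN,Po}. The known sharp results for $n\ge2$, such as \cite{MP,JMOS,BZ,FZ}, exclude bubbling. Set
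\[
\Psi(\eps)=\begin{cases}\eps\log(e+1/\eps),&n=2,\\ \eps^{1/(n-1)},&n\ge3,\end{cases}
\qquad P_N(v)=(n+1)(N\omega)^{\frac1{n+1}}v^{\frac n{n+1}}.
\]
Thus $P_N(v)$ is the perimeter of $N$ disjoint equal balls of total volume $v$. The admissible sets below are the bounded $C^2$-sets and, more generally, the sets with a small singular part defined in Section 2.

\begin{theorem}\label{thmalex}
Let $n\ge2$ and $C_0\ge1$. There are $\delta,C>0$, depending only on $n$ and $C_0$, with the following property. Let $E\subset\R^{n+1}$ be admissible, $P(E)\le C_0$, $|E|\ge1/C_0$, and suppose that
\[
\eps:=\|H_E-\lambda\|_{L^1(\pa E)}\le\delta
\]
for some $\lambda\in\R$. Then $1/C\le\lambda\le C$, and there is a union $F$ of $N\le C$ disjoint open balls of radius $n/\lambda$ such that:
\begin{itemize}
\item[(i)] $|P(E)-P(F)|+\big||E|-|F|\big|\le C\eps$.
\item[(ii)] $|P(E)-P_N(|E|)|\le C\eps\Psi(\eps)$.
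\item[(iii)] The set $U=\{d_{\pa F}>C\Psi(\eps)\}$ satisfies
$\Ha^n(\pa E\cap U)\le C\eps^{\frac n{n-1}}$ and $|(E\Delta F)\cap U|\le C\eps^{\frac{n+1}{n-1}}$.
\item[(iv)] If $E$ is $C^2$-regular and $\|H_E-\lambda\|_{L^n(\pa E)}\le\delta$, then $\sup_{\pa E}d_{\pa F}\le C\Psi(\eps)$.
\item[(v)] If the balls are at least $\tau>0$ apart and $\eps\le\delta(n,C_0,\tau)$, then
\[
|P(E)-P_N(|E|)|\le C(n,C_0,\tau)\int_{\pa E}\min\{|H_E-\lambda|,|H_E-\lambda|^2\}\,d\Ha^n.
\]
\end{itemize}
\end{theorem}

Parts (i) and (iv) give the optimal form of the two estimates in \cite[Theorem 1.2]{JN}. Part (v) extends the quadratic inequality of \cite{JMOS} to all dimensions. A ball of radius close to $n/\lambda$ shows that (i) is optimal. The next theorem shows the same for (ii) and (iv), even with the $L^\infty$-norm in place of the $L^1$-norm, and for the $L^1$-rate in Theorem \ref{thmflow}.

\begin{theorem}\label{thmsharp}
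Let $n\ge2$.
\begin{itemize}
\item[(i)] There is a sequence of smooth sets $E$, converging in volume and perimeter to two tangent unit balls, with $0<\eps:=\|H_E-n\|_{L^\infty(\pa E)}\to0$ and
\[
P(E)-P_2(|E|)\ge c\,\eps\Psi(\eps),\qquad \sup_{\pa E}d_{\pa F}\ge c\,\Psi(\eps)
\]
for every union $F$ of disjoint unit balls.
\item[(ii)] There is a smooth connected solution of \eqref{flow}, defined for all $t\ge0$, which converges to a union $F$ of two tangent balls and satisfies, for $t\ge1$,
\[
|E_t\Delta F|\ge c\,e^{-C\sqrt t}\quad\text{if }n=2,\qquad |E_t\Delta F|\ge c\,t^{-1/(n-2)}\quad\text{if }n\ge3.
\]
\end{itemize}
\end{theorem}

By \cite[Corollary 1.2]{JN2}, the solution in (ii) is also the unique flat flow with its initial set. We do not know whether the power $1/2$ in the uniform estimate of Theorem \ref{thmflow} can be removed when $n\ge3$.

\subsection*{Outline of the proofs}
We start from Reilly's proof of the Alexandrov theorem \cite{Re}, whose quantitative use goes back to \cite{CM,MP}. The gradient of the torsion function need not be uniformly bounded, so an $L^1$-error in the curvature cannot be absorbed. We replace this gradient by a bounded field $X$ coming from a quasilinear equation. The map $x-X$ is then almost locally constant, and its values are the centers of the balls. Cutting off in these values, rather than in space, separates tangent balls at a cost of only $\eps^{n/(n-1)}$. The same power, and a logarithm for $n=2$, occur in tilt-excess estimates for varifolds \cite{Bra,KM}.

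Theorem \ref{thmalex}(ii) is a \L ojasiewicz inequality, and we apply it to the discrete flow as in \cite{JMPS}. The slow solution consists of two balls pulled together by a catenoidal neck. The neck is unstable, and we find the solution by shooting between pinching and opening. A shooting argument of this kind was used for the mean curvature flow by Chen and Sun \cite{CS}.

\section{Notation and preliminary results}

We denote by $\nu$ the outer normal, by $H=H_E$ the sum of the principal curvatures and by $\mu$ the restriction of $\Ha^n$ to $\pa E$. Integrals over $\pa E$ are taken with respect to $\mu$. We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. In Sections 2 and 3 the constants depend only on $n$ and $C_0$. The sharp Sobolev inequality for a function $g$ on $\bar E$, extended by zero, reads
\begin{equation}\label{sob}
(n+1)\omega^{\frac1{n+1}}\|g\|_{L^{(n+1)/n}(E)}\le\int_E|\nabla g|+\int_{\pa E}|g|.
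\end{equation}

\begin{lemma}[{\cite[Lemmas 2.4 and 3.2]{JN}}]\label{JNlemma}
Let $E$ be bounded, with $P(E)\le C_0$, $|E|\ge1/C_0$ and distributional mean curvature $H\in L^1$. For every $\lambda\in\R$,
\[
1/C-C\|H-\lambda\|_{L^1}\le\lambda\le C+C\|H-\lambda\|_{L^1}.
\]
Moreover, there is $\delta_n>0$ such that if $E$ is $C^2$-regular, $\lambda>0$ and $\|H-\lambda\|_{L^n}\le\delta_n$, then $\mu(B_s(x))\ge\delta_ns^n$ for $x\in\pa E$ and $s\le\delta_n/\lambda$.
\end{lemma}

A bounded open set $E$ is \emph{admissible} if it is $C^2$-regular outside a compact set $\Sigma\subset\pa E$ with $\Ha^{n-1}(\Sigma)=0$, if $H\in L^1(\mu)$, and if $\mu(B_s(x))\le C_Es^n$ for all balls.

\begin{lemma}\label{approx}
For admissible $E$ there are uniformly bounded smooth sets $E_j\to E$ in $L^1$ such that $P(E_j)\to P(E)$ and $\int_{\pa E_j}\Lambda(H_{E_j})\to\int_{\pa E}\Lambda(H_E)$ for every Lipschitz function $\Lambda$.
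\end{lemma}

\begin{proof}
Cover $\Sigma$ by finitely many balls of radii $r_i$ with $\sum r_i^{n-1}<\tau<1$, and let $\zeta$ be the sum of the corresponding standard cut-off functions. Then $\zeta\ge1$ near $\Sigma$ and
\[
\int_{\R^{n+1}}(\zeta+|\nabla\zeta|+|D^2\zeta|)+\int_{\pa E}(\zeta+|\nabla\zeta|)\le C\tau ,
\]
with $C$ depending on $E$. After an arbitrarily small $C^2$-perturbation, $\pa E$ is smooth in $\{\zeta<3/4\}$. By Sard's theorem and the coarea formula, some level set $S=\{\zeta=t\}$, $1/4<t<1/2$, is smooth, is transversal to $\pa E$ and satisfies
\[
\int_S(1+|H_S|)\,d\Ha^n+\Ha^{n-1}(S\cap\pa E)\le C\tau.
\]
Rounding the edge of $E\cap\{\zeta<t\}$ at a small scale adds at most $C\Ha^{n-1}(S\cap\pa E)$ to the integral of $1+|H|$. Now let $\tau\to0$.
\end{proof}

\begin{lemma}\label{except}
There is $\eta_0>0$ with the following property. Let $E$ be smooth, $P(E)\le C_0$, and let $m\ge(|H|-n-1)_+\mu$ be a measure on $\R^{n+1}$ of mass at most $\vartheta$, where $0<\vartheta\le\eta\le\eta_0$. There is $Z\subset\pa E$ with $\mu(Z)\lesssim(\vartheta/\eta)^{n/(n-1)}$ such that for $x\in\pa E\setminus Z$
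\[
\mu(B_s(x))\asymp s^n\quad(s\le1),\qquad \int_0^\infty\Big(\frac{m(B_s(x))}{s^{n-1}}\Big)^\beta\frac{ds}s\lesssim\eta^\beta\quad(\beta=\tfrac12,1).
\]
\end{lemma}

\begin{proof}
Let $\ell=(\vartheta/\eta)^{1/(n-1)}$, and let $Z$ consist of the points $x\in\pa E$ with $m(B_s(x))>\vartheta(s/\ell)^n$ for some $s$. For $x\notin Z$ we have $s^{1-n}m(B_s(x))\le\eta\min\{s/\ell,(\ell/s)^{n-1}\}$, which gives the integral bounds. The monotonicity formula \cite[\S17]{Si} gives
\[
\frac{\mu(B_s(x))}{s^n}\lesssim\frac{\mu(B_t(x))}{t^n}+\int_s^t\frac{m(B_\tau(x))}{\tau^n}\,d\tau,\qquad 0<s\le t\le5.
\]
The two density bounds follow by taking $t=5$ and by letting $s\to0$. For $x\in Z$ let $s_x\le\ell$ be the supremum of the radii in the definition of $Z$. Then $m(B_{s_x}(x))\ge\vartheta(s_x/\ell)^n$, while the same formula gives $\mu(B_{5s_x}(x))\lesssim s_x^n$. Vitali's covering theorem yields $\mu(Z)\lesssim\ell^n$.
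\end{proof}

Next we prove Minkowski's formula with an error that does not involve the diameter.

\begin{lemma}\label{mink}
Let $E$ be smooth and bounded, $P(E)\le C_0$, and let $\eps=\|H-n\|_{L^1}>0$ be small. Then $|P(E)-(n+1)|E||\lesssim\eps$, and $E$ is covered, up to volume $C\eps$, by $C$ unit balls.
\end{lemma}

\begin{proof}
Apply Lemma \ref{except} with $m=|H-n|\mu$ and $\eta=\eta_0$. Then $\mu(Z)\lesssim\eps$, and by the lower density bound $\pa E\setminus Z$ is covered by $C$ unit balls. Let $I_k$ be the projection of their union on the $k$th axis. Each slice $E\cap\{x_k=t\}$ has area at most $C_0$. By the isoperimetric inequality its area is therefore at most $C$ times its perimeter. The coarea formula gives $|E\cap\{x_k\notin I_k\}|\lesssim\mu(Z)$, which proves the second claim.

Choose smooth $g_k$ with $|g_k|\lesssim1$, $0\le g_k'\le1$ and $g_k'=1$ on $I_k$. The first claim follows by inserting $Y=(g_1(x_1),\dots,g_{n+1}(x_{n+1}))$ in
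\begin{equation}\label{firstvar}
\int_{\pa E}\Div_\tau Y-n\int_E\Div Y=\int_{\pa E}(H-n)\,Y\cdot\nu.\qedhere
\end{equation}
\end{proof}

\section{Quantitative Alexandrov theorem}

Part (iv) of Theorem \ref{thmalex} follows from (iii) and the density bound of Lemma \ref{JNlemma}. In the other parts we may assume that $E$ is smooth, by Lemma \ref{approx} and the lower semicontinuity of the perimeter. By Lemma \ref{JNlemma} we may rescale so that $\lambda=n$, and by Alexandrov's theorem we may assume that $\eps>0$. We write $f=H-n$.

\subsection{A nonlinear Reilly argument}

\begin{lemma}\label{field}
There are a smooth function $u\le0$ on $\bar E$, vanishing on $\pa E$, and a smooth field $X$ such that
\[
\Div X=n+1,\qquad|X|\lesssim1,\qquad X=\nabla u\ \text{ in }\{|X|<3\},\qquad X=\varphi\nu\ \text{ on }\pa E,
\]
where $\varphi\ge0$, and such that $DX$ has real eigenvalues everywhere.
\end{lemma}

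\begin{proof}
Let $M\ge3$ and $0<\kappa<1$. Take a smooth concave function $A$ with $A(t)=t$ for $t\le M$ and $A'(t)=\kappa$ for $t\ge M+1$. The problem
\[
\Div X=n+1,\qquad X=A(|\nabla u|)\frac{\nabla u}{|\nabla u|},\qquad u=0\ \text{ on }\pa E,
\]
is uniformly elliptic and has a smooth solution $u\le0$ \cite[Chapter 15]{GT}. The matrix $DX$ is the product of a positive definite symmetric matrix and $D^2u$, so its eigenvalues are real. It remains to bound $X$.

Test the equation with $v_t=(-u-t)_+$, $t\ge0$. Since $sA(s)\ge Ms-M^2$, \eqref{sob} gives
\[
M\int|\nabla v_t|-M^2|\{v_t>0\}|\le(n+1)\int v_t\le C|\{v_t>0\}|^{\frac1{n+1}}\int|\nabla v_t|.
\]
As $|E|\lesssim1$, a large $M=M(n,C_0)$ yields $\int v_t\lesssim|\{v_t>0\}|^{1+1/(n+1)}$. Hence $|u|\le C$, independently of $\kappa$.

Let $d=d_{\pa E}$, and define $\psi$ on $[0,\tau]$ by $\psi(0)=0$ and $A(\psi'(d))=M+3-d/\tau$. For small $\tau$, depending on $E$ but not on $\kappa$, we have $\Div(A(\psi'(d))\nabla d)\le-(n+1)$ in $E\cap\{d<\tau\}$. Moreover $\psi'\ge1/\kappa$, so $\psi(\tau)\ge\sup|u|$ once $\kappa$ is small. By comparison $|u|\le\psi(d)$ in this collar, and thus $|X|\le M+3$ on $\pa E$. The directional derivatives of $u$ satisfy the maximum principle, so the same bound holds in $E$.
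\end{proof}

Define
\[
p=x-X,\qquad q=\tfrac12(|X|^2-1)-u.
\]
Then $\tr Dp=0$ and $\tr(Dp^2)\ge0$. On $\{|X|<3\}$, which contains $\{|q|\le1\}$, we have $\tr(Dp^2)=|Dp|^2$ and $\nabla q=-Dp\,X$. On $\pa E$ we have $q=(\varphi^2-1)/2$. Put
\[
\mathcal D=\int_E\tr(Dp^2)+n\int_{\pa E}(\varphi-1)^2,\qquad \eps_*=\int_{\pa E}\min\{|f|,f^2\},\qquad\vartheta=\mathcal D+\eps_*,\qquad\fa=\vartheta^{\frac n{n-1}}.
\]

\begin{proposition}\label{reilly}
If $\eps$ is small, then $\vartheta\lesssim\eps$ and the following hold.
\begin{itemize}
\item[(i)] Every Lipschitz function $g$ satisfies $\int_{\pa E}|g|\lesssim\int_E(|\nabla g|+|g|)+\fa\sup|g|$.
\item[(ii)] There is $c_0>0$ such that if $\zeta:\bar E\to[0,1]$ is Lipschitz and $|\{\zeta>0\}|\le c_0$, then
\[
|\{\zeta=1\}|^{\frac n{n+1}}+\mu(\{\zeta=1\})\lesssim\Big(\vartheta+\int_E|\nabla\zeta|^2\Big)^{\frac n{n-1}}.
\]
\item[(iii)] $Q:=\fa+\int_{\pa E}q^2+\int_E\min\{q^2,1\}\lesssim\min\{\vartheta,\eps\Psi(\eps)\}$.
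\end{itemize}
\end{proposition}

\begin{proof}
\step1 If $W$ is normal on $\pa E$, the divergence theorem for $W\Div Y-DY\,W$ gives
\begin{equation}\label{null}
\int_{\pa E}(W\cdot\nu)\Div_\tau Y=\int_E\big(\Div W\Div Y-\tr(DW\,DY)\big).
\end{equation}
Take $W=X$ and $Y=gX$, so that $\Div_\tau Y=g\varphi H$. Since $\int_E\Div(gX)=\int_{\pa E}g\varphi$, we obtain
\begin{equation}\label{weighted}
\int_E\big(g\tr(Dp^2)-\nabla g\cdot Dp\,X\big)+n\int_{\pa E}g\varphi(\varphi-1)=-\int_{\pa E}fg\varphi^2.
\end{equation}
This extends to Lipschitz $g$ by approximation. With $g=1$ and $\int_{\pa E}\varphi=(n+1)|E|$ it becomes
\begin{equation}\label{D}
\mathcal D=n\big(P(E)-(n+1)|E|\big)-\int_{\pa E}f\varphi^2.
\end{equation}
Thus $\vartheta\lesssim\eps$ by Lemma \ref{mink}.

\step2 We claim that $\mu(\{\varphi\le1/2\})\lesssim\fa$. Let $W=\beta(|X|)X$, where $\beta$ is smooth and supported in $(1/2,2)$, $0\le s\beta(s)\le1$, and $s\beta(s)=1$ on $[3/4,3/2]$. Then $\theta=1-W\cdot\nu$ takes values in $[0,1]$, equals $1$ where $\varphi\le1/2$, and satisfies $\int_{\pa E}\theta\lesssim\vartheta$. Also $|DW|\lesssim1+\tr(Dp^2)^{1/2}$, and by \eqref{null}
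\[
\Big|\int_{\pa E}\theta\Div_\tau Y\Big|\lesssim\int_{\pa E}|H||Y|+\int_E|DW||DY|.
\]
Apply Lemma \ref{except} to $m=(|f|-1)_+\mu+\tr(Dp^2)1_E\,dx$, and fix $x_0\in\pa E\setminus Z$. Let $\gamma$ be a nonincreasing cut-off function with $\gamma=1$ on $[0,1/2]$ and $\gamma=0$ on $[1,\infty)$. Set
\[
I(s)=s^{-n}\int_{\pa E}\theta\,\gamma(|x-x_0|/s),\qquad Y=\gamma(|x-x_0|/s)(x-x_0).
\]
Since $\theta\ge0$ and $\gamma'\le0$, for $s\le1$ we have
\[
-I'(s)\le s^{-n-1}\int_{\pa E}\theta\Div_\tau Y\lesssim1+\frac{m(B_s(x_0))}{s^n}+\frac1s\Big(\frac{m(B_s(x_0))}{s^{n-1}}\Big)^{1/2}.
\]
Integration over $(0,s_0)$ gives $\theta(x_0)\lesssim\vartheta s_0^{-n}+s_0+\eta^{1/2}$. Fixing $s_0$ and $\eta$ small, we get $\theta(x_0)<1$ for small $\vartheta$. Hence $\{\varphi\le1/2\}\cap\pa E\subset Z$, and the claim follows. Since $\int_{\pa E}\varphi|g|=\int_E\Div(|g|X)$, it implies (i).

\step3 For (ii) let $g=\zeta^{2n/(n-1)}$, $J=\int_Eg^{(n+1)/n}$ and $\kappa=\vartheta+\int_E|\nabla\zeta|^2$. By \eqref{sob}, (i) and H\"older's inequality,
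\[
J^{\frac n{n+1}}+\int_{\pa E}g\lesssim\kappa^{1/2}J^{1/2}+c_0^{\frac1{n+1}}J^{\frac n{n+1}}+\kappa^{\frac n{n-1}}.
\]
For small $c_0$, Young's inequality gives (ii).

\step4 Use \eqref{weighted} with $g=\max\{-t,\min\{q,t\}\}$, $0<t\le1$. On $\pa E$ we have $g(\varphi-1)\ge0$, and $g\varphi(\varphi-1)\gtrsim t^2$ where $|q|>t$ and $\varphi>1/2$. Together with Step 2 this gives
\[
\int_{\{|q|<t\}}|\nabla q|^2\lesssim\eps t,\qquad\mu(\{|q|>t\})\lesssim\eps/t.
\]
Apply \eqref{sob} to $\min\{(|q|/t-1)_+,1\}$. It shows that $|\{|q|>2t\}|\le c_0$ for $C\eps\le t\le1/4$. Then (ii), with $\zeta=\min\{(|q|/2t-1)_+,1\}$, yields
\[
|\{|q|>t\}|+\mu(\{|q|>t\})\lesssim\min\{1,(\eps/t)^{\frac n{n-1}}\}\qquad\text{for all }0<t\le1.
\]
As $q$ is bounded on $\pa E$, integration against $t\,dt$ gives $Q\lesssim\eps\Psi(\eps)$.

Finally, $\int_{\pa E}q^2+\int_{\{|q|<1\}}|\nabla q|^2\lesssim\vartheta$. For $g=\min\{q^2,1\}$, \eqref{sob} therefore gives $\int_Eg\lesssim(\vartheta\int_Eg)^{1/2}+\vartheta$. Hence $Q\lesssim\vartheta$.
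\end{proof}

\subsection{Proof of Theorem \ref{thmalex}}

\begin{proof}
Arguing by contradiction, it suffices to take a sequence of sets with $\eps\to0$ and to prove the estimates along a subsequence, with constants independent of the index. We omit the index.

\step1 We identify the balls by the concentration-compactness argument of Lions \cite{Li}. Let $\beta:\R\to[0,1]$ be smooth, equal to $1$ on $[-1/8,1/8]$ and supported in $(-1/4,1/4)$. Let $\psi\ge0$ be bounded and Lipschitz, and put $g=\beta(q)\psi(p)$. Then $\int_E|\nabla g|=o(1)$ and
\[
\int_{\pa E}g=\int_{\pa E}\varphi g+o(1)=(n+1)\int_Eg+o(1).
\]
Let $\sigma$ be the image of $1_E\,dx$ under $p$. Since $q\to0$ in measure, \eqref{sob} gives
\[
\omega^{\frac1{n+1}}\|\psi\|_{L^{(n+1)/n}(\sigma)}\le\int\psi\,d\sigma+o(1),
\]
uniformly under translations of $\psi$.

By Lemma \ref{mink} and $|X|\lesssim1$, the measure $\sigma$ is carried, up to mass $o(1)$, by $C$ unit balls. Along a subsequence these form clusters of bounded diameter whose mutual distances diverge, and $\sigma$ converges weakly after translating each cluster. By the last inequality, each limit measure gives every Borel set either mass zero or mass at least $\omega$. It is therefore a finite sum of atoms.

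We obtain points $y_1,\dots,y_N$, at mutual distances at least some $c>0$, such that $\dist(p,\{y_i\})\to0$ in measure and each set $E^i=\{|p-y_i|<c/2\}$ has volume at least $\omega-o(1)$. Since $|x-p|^2\le1+2q$, we also have $|E^i\setminus B_1(y_i)|\to0$. Hence
\[
|E^i\Delta B_1(y_i)|\to0,\qquad|y_i-y_j|\ge2-o(1),\qquad1\le N\le C.
\]

The functions $\chi_i=\beta(q)\beta(|p-y_i|)$ have disjoint supports, and $\int_E|\nabla\chi_i|^2\lesssim\vartheta$. Proposition \ref{reilly}(ii), with $\zeta=1-\beta(2q)\beta(2\dist(p,\{y_i\}))$, shows that $G=\{\sum_i\chi_i<1\}$ satisfies
\begin{equation}\label{cut}
|G|\lesssim\fa^{\frac{n+1}n},\qquad\mu(G)\lesssim\fa,\qquad\text{and so}\qquad\int_E|\nabla\chi_i|\lesssim(\vartheta|G|)^{1/2}\lesssim\fa .
\end{equation}
Define $z_i=\int_E\chi_ip\big/\int_E\chi_i$. Then $z_i-y_i\to0$.

\step2 Fix $i$, translate so that $z_i=0$, and write $\chi=\chi_i$ and $w=\frac12(|x|^2-1)-u$. On the support of $\chi$ we have $|p|\le1/3$, $|x|\le2$ and
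\begin{equation}\label{w}
\nabla w=p,\qquad\Delta w=0,\qquad q=w-x\cdot p+\tfrac12|p|^2.
\end{equation}
On the part of $\pa E$ in this support, $\varphi\ge2^{-1/2}$ and $|x|>1/4$. We claim that
\begin{equation}\label{T}
T:=\int_E\chi(|p|^2+w^2)+\int_{\pa E}\chi(|p|^2+w^2)\lesssim Q.
\end{equation}
Rellich's field $|p|^2x-2(x\cdot p)p$ has divergence $(n-1)|p|^2$. By \eqref{w} and $x=p+\varphi\nu$, its normal component on $\pa E$ is $\varphi|p|^2-2(w-q)p\cdot\nu$. We integrate this field and the field $wp$ against $\chi$, and apply Proposition \ref{reilly}(i) to $\chi w^2$. By \eqref{cut},
\begin{gather*}
\int_{\pa E}\chi|p|^2\lesssim\int_{\pa E}\chi w^2+\int_E\chi|p|^2+Q,\\
\int_E\chi|p|^2\lesssim\int_{\pa E}\chi|w||p|+\fa,\qquad\int_{\pa E}\chi w^2\lesssim\int_E\chi(|w||p|+w^2)+\fa.
\end{gather*}
Young's inequality gives
\begin{equation}\label{T2}
T\lesssim Q+\int_E\chi w^2.
\end{equation}
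In particular $T\to0$, because $\chi p$ and $\chi q$ tend to zero in measure.

Suppose that $Q=o(T)$ along a subsequence. The functions $v=\chi w1_E/\sqrt T$ and $\chi w^21_E/T$ are supported in $\bar B_2$ and bounded in $BV(\R^{n+1})$. We may assume that $v\to v_\infty$ in $L^1$ and $\chi p1_E/\sqrt T\rightharpoonup p_\infty$ in $L^2$. Both limits vanish outside $B_1$, and $\int p_\infty=0$ by the choice of $z_i$.

Since $w=\frac12(|x|^2-1)$ on $\pa E$, for each fixed $s<1$ we have $\int_{\pa E\cap B_s}\chi\le C_sT=o(\sqrt T)$. Boundary terms inside $B_1$ therefore disappear in the limit. By \eqref{cut} and \eqref{w},
\[
\nabla v_\infty=p_\infty,\qquad\Div p_\infty=0,\qquad v_\infty=x\cdot p_\infty\qquad\text{in }B_1.
\]
Thus $v_\infty$ is harmonic and one-homogeneous, hence linear. As $\int p_\infty=0$, it vanishes. So $\chi w^21_E/T$ tends to zero in measure. Being bounded in $L^{(n+1)/n}$, it tends to zero in $L^1$. This contradicts \eqref{T2} and proves \eqref{T}.

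\step3 We prove (i) and (ii). On $\pa E$ we have $|\nu-x|\le|\varphi-1|+|p|$, so $\int_{\pa E}\chi|\nu-x|^2\lesssim Q$. The field
\[
W=\frac1{n+1}\Big(nx+\frac x{\max\{|x|,1/4\}^{n+1}}\Big)
\]
satisfies $\Div W=n+4^{n+1}1_{B_{1/4}}$, and $W\cdot\nu=1+O(|\nu-x|^2)$ for $1/4\le|x|\le2$. In $B_{1/4}$ the function $\chi1_E$ has total variation $O(\fa)$ and equals $1$ on at least half of the ball. By Poincar\'e's inequality, $\int_{B_{1/4}}(1-\chi1_E)\lesssim\fa$. The divergence theorem for $\chi W$ now gives $\int_{\pa E}\chi-n\int_E\chi=\omega+O(Q)$. Summing over $i$,
\begin{equation}\label{energy}
P(E)-n|E|=N\omega+O(Q).
\end{equation}
With Lemma \ref{mink} this gives (i) for any union of $N$ disjoint unit balls. Since $nv+N\omega-P_N(v)$ vanishes to second order at $v=N\omega$, we also get
\begin{equation}\label{energy2}
|P(E)-P_N(|E|)|\lesssim Q+\eps^2,
\end{equation}
which proves (ii).

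\step4 We prove (iii). In this step we enlarge $\fa$ to $C\eps^{n/(n-1)}$ and write $\Psi=\Psi(\eps)$. Let $S(t)=\pa E\cap\{\chi>0,\ |w|>t\}$ and $t_0=C(\eps\Psi)^{1/2}\lesssim\Psi$. By \eqref{T} and \eqref{cut}, $|\{\chi>0,\ |w|>t_0\}|\le c_0$ if $C$ is large. For $t_0\le s<t$, testing $\Delta w=0$ with $\chi\,\mathrm{sgn}(w)\min\{(|w|-s)_+,t-s\}$ gives
\[
\int_{E\cap\{s<|w|<t\}}\chi|p|^2\lesssim(t-s)\Big(\int_{S(s)}\chi|p|+\fa\Big).
\]
Proposition \ref{reilly}(ii), with $\zeta=\chi\min\{(|w|-s)_+/(t-s),1\}$, then yields
\[
\mu(\{\chi>0,\ |w|\ge t\})\le C_1\fa+C_1\Big[\frac1{t-s}\Big(\int_{S(s)}\chi|p|+\fa\Big)\Big]^{\frac n{n-1}}.
\]
Let $m_k=2^{-k}P(E)$, let $t_k$ be the least $t\ge t_0$ with $\mu(S(t))\le m_k$, and let $K$ be the last index with $m_K\ge2C_1\fa$. If $t_{k+1}>t_k$, the left side at $t=t_{k+1}$ is at least $m_{k+1}$. Hence
\[
t_{k+1}-t_k\lesssim m_k^{-\frac{n-1}n}\Big(\int_{S(t_k)}\chi|p|+\fa\Big),\qquad k<K.
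\]
The sets $S(t_k)$ are nested, so the function $\sum_{k<K}m_k^{-(n-1)/n}1_{S(t_k)}$ has squared $L^2(\mu)$-norm at most $C\sum_{k<K}m_k^{(2-n)/n}\lesssim\Psi/\eps$. By the Cauchy--Schwarz inequality and \eqref{T},
\[
t_K\lesssim t_0+(\eps\Psi)^{1/2}(\Psi/\eps)^{1/2}+\fa^{1/n}\lesssim\Psi.
\]
Thus, for some $d\asymp\Psi$ and every $i$,
\[
\mu\big(\{\chi_i>0,\ \big||x-z_i|-1\big|>d\}\big)\lesssim\fa.
\]
It follows that $\chi_i1_E$ has total variation $O(\fa)$ in $B_{1-d}(z_i)$ and outside $\bar B_{1+d}(z_i)$. By the Sobolev--Poincar\'e inequality and \eqref{cut}, it equals $1$ in the first region and $0$ in the second, except on a set of volume $O(\fa^{(n+1)/n})$.

Since the supports of the $\chi_i$ are disjoint, $|B_{1-d}(z_i)\cap B_{1-d}(z_j)|\lesssim\Psi^{n+1}$ for $i\ne j$. This forces $|z_i-z_j|\ge2-C\Psi$. Group the points $z_i$ by joining those at distance less than $3$, and dilate each group about one of its points by the factor $1+C\Psi$. The new points $x_i$ satisfy $|x_i-z_i|\lesssim\Psi$ and $|x_i-x_j|\ge2$. Then (iii) holds with $F=\bigcup_iB_1(x_i)$.

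\step5 We prove (v), with $\fa=\vartheta^{n/(n-1)}$ again and constants depending on $\tau\le1$. Choose $Y$, bounded in $C^1$, with $Y=x-z_i$ in $B_{1+\tau/3}(z_i)$. Let $w_i$ be the function $w$ of Step 2 and $G_i=\{\chi_i=1,\ |w_i|<\tau/4\}$. We have $T\lesssim Q\lesssim\vartheta$, so Proposition \ref{reilly}(ii) applies to $\chi_i\min\{(8|w_i|/\tau-1)_+,1\}$. With \eqref{cut}, it shows that $\bar E\setminus\bigcup_iG_i$ has volume and $\mu$-measure $O(\fa)$. Therefore \eqref{firstvar} and \eqref{D} give
\[
\mathcal D=\int_{\pa E}f\,(Y\cdot\nu-\varphi^2)+O(\fa).
\]
On $G_i\cap\pa E$ the bracket equals $(p-z_i)\cdot\nu+\varphi(1-\varphi)$. Hence it is bounded on $\pa E$, with $L^2$-norm $O(\vartheta^{1/2})$. It follows that $\vartheta\lesssim\eps_*+(\eps_*\vartheta)^{1/2}+\vartheta^{n/(n-1)}$, that is, $\vartheta\lesssim\eps_*$. Since $\eps^2\lesssim\eps_*$, (v) follows from \eqref{energy2}.
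\end{proof}

\section{Asymptotic behavior of the volume preserving mean curvature flow}

Let $|E_0|=\omega$ and $h>0$. The set $E_k$, $k\ge1$, is defined recursively as a minimizer of
\[
P(E)+\frac1h\int_E\bar d_{E_{k-1}}\,dx+\frac1{\sqrt h}\big||E|-\omega\big|.
\]
Here $\bar d$ is the signed distance, negative inside, and the boundary of a set is the support of its Gauss--Green measure. We put $E^h_t=E_{\lfloor t/h\rfloor}$. A \emph{flat flow} is a family $(E_t)$ such that $E^h_t\to E_t$ in $L^1$ for every $t>0$, along a sequence $h\to0$. It has volume $\omega$ and is bounded on bounded time intervals.

\subsection{Preliminary results}
Write $e_k=P(E_k)+h^{-1/2}||E_k|-\omega|$. The following facts are from \cite[Section 3]{MSS}; see also \cite[Section 4.1]{JN}.

\begin{proposition}\label{mss}
For small $h$ and $k\ge2$ the following hold, with $\gamma=\gamma(n)\ge1$ and $C=C(n,P(E_0))$.
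\begin{itemize}
\item[(i)] $E_k$ is admissible, and every boundary point touched by a ball from either side is regular. At regular points $V_k:=\bar d_{E_{k-1}}/h=\lambda_k-H_{E_k}$, where $\lambda_k$ is a constant. If $|E_k|\ne\omega$, then $|\lambda_k|=h^{-1/2}$.
\item[(ii)] $d_{\pa E_{k-1}}\le\gamma\sqrt h$ on $E_k\Delta E_{k-1}$ and on $\pa E_k$.
\item[(iii)] $e_k\le P(E_0)$, and $\eps_k:=\|V_k\|_{L^2(\pa E_k)}$ satisfies $h\eps_k^2\le C(e_{k-1}-e_k)$.
\item[(iv)] $|E_k\Delta E_{k-1}|\le C\big(\ell+h(e_{k-1}-e_k)/\ell\big)$ for $0<\ell\le\sqrt h/C$.
\end{itemize}
\end{proposition}

We also need a clearing-out lemma. Its proof uses the normal map, as in \cite{MR,JN}.

\begin{lemma}\label{clear}
For $\Lambda>0$ there is $\theta=\theta(n,\Lambda)>0$ with the following property. Let $r\le1$, and let $J$ be a set of consecutive indices $k\ge2$, ending at $m$, with $4r^2\le h\,\#J\le5r^2$. Suppose that
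\[
|\lambda_k|\le\Lambda,\qquad\Ha^n(\pa E_k\cap B_{3r}(x_0))\le\theta r^n,\qquad|E_k\cap B_r(x_0)|\le\theta r^{n+1}
\]
for $k\in J\setminus J'$, where $\sum_{J'}h(1+|\lambda_k|)\le\theta r^2$. Then $x_0\notin E_m$. The same holds with the sets replaced by their complements.
\end{lemma}

\begin{proof}
For $y\in B_r(x_0)$ let $d_k=\dist(y,E_k)$, and let $x$ be a nearest point of $\bar E_k$. If $0<d_k\le2r$, then $H_{E_k}(x)\ge-n/d_k$ and $d_{k-1}\le d_k+hV_k(x)_+$. If $d_k=0$, then $d_{k-1}\le\gamma\sqrt h$. Using $h|V_k|\le\gamma\sqrt h$, in both cases we get
\begin{equation}\label{badstep}
d_{k-1}^2\le d_k^2+Ch(1+|\lambda_k|).
\end{equation}
If $-V_k(x)d_k>\gamma^2$, then $d_k>\gamma\sqrt h\ge h|V_k(x)|$. The ball of radius $h|V_k(x)|$ about $x$ lies in $E_{k-1}$, so $d_{k-1}\le d_k-h|V_k(x)|$ and
\begin{equation}\label{goodstep}
d_{k-1}^2\le d_k^2-h.
\end{equation}

Call $k$ bad for $y$ if $k\in J'$, or $d_k=0$, or $0<d_k\le2r$ and $-V_k(x)d_k\le\gamma^2$ at some nearest point. In the last case $y=x+d_k\nu(x)$ with $x\in B_{3r}(x_0)$. The principal curvatures at $x$ satisfy $1+d_k\kappa_j\ge0$, so the Jacobian of the normal map is
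\[
\prod_j(1+d_k\kappa_j)\le(1+d_kH_{E_k}(x)/n)^n\le C.
\]
By the area formula, each $k\in J\setminus J'$ is bad only on a set of volume $C\theta r^{n+1}$. Averaging over $y$, we find a point for which $\sum_{k\text{ bad}}h(1+|\lambda_k|)\le C\theta r^2$.

If $x_0\in E_m$, then $d_m\le r$. Backward induction with \eqref{badstep} and \eqref{goodstep} gives $d_k\le2r$ throughout $J$, and it ends with $0\le r^2-4r^2+C\theta r^2$. This is false for small $\theta$. For the complements, reverse the signs of $V_k$, $\lambda_k$ and $H$.
\end{proof}

\subsection{Proof of Theorem \ref{thmflow}}

\begin{proof}
\step1 By Helly's theorem we may assume that $e_{\lfloor t/h\rfloor}\to e(t)$ for every $t>0$, with $e$ nonincreasing. Let $\mathcal P=\{P_N(\omega):N\ge1\}$. If $\eps_k$ is small, then $\lambda_k$ is bounded by Lemma \ref{JNlemma}. Hence $|E_k|=\omega$ and $e_k=P(E_k)$ for small $h$. Theorem \ref{thmalex}(ii) gives
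\[
\eps_k^2\gtrsim\Theta(\dist(e_k,\mathcal P)),\qquad\Theta(y)=\begin{cases}y/\log(e+1/y),&n=2,\\y^{2(n-1)/n},&n\ge3.\end{cases}
\]
If $\eps_k$ is not small, this holds because $e_k$ is bounded. Summing Proposition \ref{mss}(iii) and letting $h\to0$, we obtain
\begin{equation}\label{ode}
e(s)-e(t)\ge c\int_s^t\Theta(\dist(e(\tau),\mathcal P))\,d\tau,\qquad0<s<t.
\end{equation}
Thus $e(t)$ decreases to some $P_N(\omega)$. For large $t$ the function $y=e-P_N(\omega)$ equals $\dist(e,\mathcal P)$, so $y'\le-c\Theta(y)$ in the sense of distributions. Hence $y(t)\lesssim\rho(t)^n$, for a suitable $c$ in the definition of $\rho$.

\step2 Sum Proposition \ref{mss}(iv) with $\ell=\beta h$, let $h\to0$ and optimize in $\beta>0$. This gives
\begin{equation}\label{holder}
\limsup_{h\to0}\sup_{\tau,\tau'\in[s,t]}|E^h_\tau\Delta E^h_{\tau'}|\lesssim\sqrt{(t-s)\,y(s)}.
\end{equation}
Summing over the intervals $[2^jt,2^{j+1}t]$ shows that $E_t$ converges in $L^1$ to a set $F$, with $|E_t\Delta F|\lesssim\rho(t)$.

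For small $h$ there is a step with $kh\in(t,t+1]$ and $\eps_k^2\lesssim\rho(t)^n$. By Theorem \ref{thmalex}, $E_k$ is close to a union of disjoint equal balls, and their number is $N$ because $e_k$ is close to $P_N(\omega)$. Letting $t\to\infty$ shows that $F$ is such a union. Since $P(E_t)\le e(t)\to P(F)$, lower semicontinuity gives $P(E_t)\to P(F)$.

If the balls of $F$ do not touch, then at large times the balls associated with $E_k$ are uniformly separated. By Theorem \ref{thmalex}(v) and Fatou's lemma, \eqref{ode} then holds for large $s$ with $\Theta(y)=y$. The same estimates follow with $\rho(t)=e^{-ct}$.

\step3 Let $t$ be large, $r=K\rho(t)^{1/2}$, and let $\beta>0$ be small. Choose $K=K(\beta)$ so large that
\[
y(t-1)\le\beta r^2\,\Psi^{-1}(\beta r)^2.
\]
This is possible since $y(t-1)\lesssim\rho(t)^n$; for $n=2$ we first decrease $c$ so that $y(t-1)\lesssim\rho(t)^3$. Among the steps with $kh\in(t-1,t]$, let $J'$ consist of those with $\Psi(\eps_k)>\beta r$. Since $|\lambda_k|\lesssim1+\eps_k$, Proposition \ref{mss}(iii) gives $\sum_{J'}h(1+|\lambda_k|)\lesssim\beta r^2$ for small $h$.

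For the other steps $\lambda_k$ is bounded, and Theorem \ref{thmalex} provides a union of balls $F_k$. By \eqref{holder}, $|F_k\Delta F|\lesssim\beta r+\rho(t)\lesssim\beta r$. So the centers and radii of $F_k$ and $F$ differ by $O(\beta r)$. By Theorem \ref{thmalex}(iii),
\[
\Ha^n(\pa E_k\cap\{d_{\pa F}>r\})\lesssim(\beta r)^n,\qquad|(E_k\Delta F)\cap\{d_{\pa F}>r\}|\lesssim(\beta r)^{n+1}.
\]
For small $\beta$, Lemma \ref{clear} applies at every $x_0$ with $d_{\pa F}(x_0)>5r$. Therefore $E^h_t\Delta F\subset\{d_{\pa F}\le5r\}$, and we let $h\to0$.
\end{proof}

\section{Optimality of the estimates}

In this section $c$, $C$, $\lesssim$ and $\asymp$ refer to dimensional constants.

\subsection{Dumbbells}
Write $x=(x',z)$ and $r=|x'|$. We consider smooth sets that are rotationally symmetric about the $z$-axis and even in $z$. The upper half $M$ of the boundary is generated by a simple arc from $(r,z)=(a,0)$ to the axis, and we call $a$ the neck radius. Parametrize the arc by arclength $s$, with tangent $(\cos\theta,\sin\theta)$. Then $\nu=(\sin\theta,-\cos\theta)$ and $H=\theta'+(n-1)\sin\theta/r$. The flux satisfies
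\begin{equation}\label{flux}
\Phi:=r^{n-1}\sin\theta-r^n,\qquad\Phi'=(H-n)r^{n-1}\cos\theta.
\end{equation}
The initial part of the arc will be a graph $z=u(r)$, $a\le r\le1/2$, called the lower sheet. Let $u_0(r)=1-\sqrt{1-r^2}$. Where $\Phi>0$ and $\sin\theta\le0.9$, we have $u_r-u_0'\asymp\Phi r^{1-n}$. Consequently, if $a$ is small, $u(2a)\lesssim a$, and $\Phi=(1+o(1))a^{n-1}$ on $[2a,r_1]$ with $a^{1-1/(2n)}\le r_1\le1/4$, then
\begin{equation}\label{height}
u-u_0\lesssim\Psi(a^{n-1})\ \text{ on }[a,r_1],\qquad u(r_1)-u_0(r_1)\asymp\Psi(a^{n-1}).
\end{equation}

Fix a cut-off function $\zeta$ with $\zeta=1$ on $[0,1/4]$ and $\zeta=0$ near $[1/2,\infty)$. Fix also a smooth concave function $\chi$ with $\chi(\xi)=\xi/2$ on $[0,1]$ and $\chi=1$ on $[3,\infty)$. Given $K\ge1$, a small $a_0$ and $a\in[a_0/K,Ka_0]$, define a set $G_a$ by prescribing on the lower sheet
\[
\Phi=\zeta(r)(\ell^{n-1}-a^n),\qquad\ell=a+(a_0-a)\chi(\xi),\qquad\xi=(r-a)/a_0,
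\]
and continuing with a unit sphere. For $\xi\le3$ we have $1-\ell/r\ge\xi/6$, hence $1-\sin\theta\ge\xi/7$. For $\xi\le1$ we have $\ell\ge r/2$. Thus the surface is smooth across $z=0$, and $u(a+3a_0)\asymp a_0$ with constants independent of $K$. Integrating as in \eqref{height}, we find that the sphere is centered at height $1+\gamma$, where $\gamma\asymp\Psi(a_0^{n-1})$.

From the formulas for the area and the volume of a body of revolution,
\[
P(G_a)-n|G_a|=2n\omega_n\int(r^{n-1}\cos^2\theta+\Phi\sin\theta)\,ds,
\]
where $\omega_n$ is the volume of the unit ball of $\R^n$. On the lower sheet the integrand is $\Gamma(r,\Phi)\,dr$, where $\Gamma=r^{n-1}\cos\theta+\Phi\tan\theta$ and $\sin\theta=r+\Phi r^{1-n}$. Comparing with two spheres, we obtain
\begin{equation}\label{J}
\frac{P(G_a)-n|G_a|-2\omega}{2n\omega_n}=\int_a^{1/2}\big(\Gamma(r,\Phi)-\Gamma(r,0)\big)\,dr-\int_0^a\Gamma(r,0)\,dr,\qquad\pa_\Phi\Gamma=\frac{\Phi r^{1-n}}{\cos^3\theta}.
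\end{equation}
In particular, the left side is at most $C_Ka_0^{n-1}\Psi(a_0^{n-1})$.

\begin{proof}[Proof of Theorem \ref{thmsharp}(i)]
Take $E=G_a$ with $a=a_0\to0$. By \eqref{flux}, $\eps\asymp a^{n-1}$. If $\sup_{\pa E}d_{\pa F}$ were much smaller than $\gamma$, then two balls of $F$ would have their centers within a small multiple of $\gamma$ of $(0,\pm(1+\gamma))$. The neck circle would then be at distance $\gtrsim\gamma$ from $\pa F$. This proves the second bound.

Since $P_2(|E|)\le n|E|+2\omega$, it remains to bound \eqref{J} from below. Its first integrand is at least $\Phi^2r^{1-n}/2$. For $n=2$ this gives the lower bound $ca^2\log(1/a)$. For $n\ge3$, substitute $r=a\tau$ and use Fatou's lemma. The lower limit of \eqref{J} divided by $a^n$ is at least
\[
\int_1^\infty\tau^{n-1}\Big(\frac1{\sqrt{1-\tau^{2-2n}}}-1\Big)d\tau-\frac1n=\frac1n\int_1^\infty\frac{\tau^{1-n}}{\sqrt{1-\tau^{2-2n}}}\,d\tau>0.
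\]
The equality follows by differentiating $\tau^n\sqrt{1-\tau^{2-2n}}$.
\end{proof}

\subsection{A slowly converging solution}

\begin{proof}[Proof of Theorem \ref{thmsharp}(ii)]
We choose a large dimensional $K$, then $L=L(K)$, and finally a small $a_0$. The constants in $O(\cdot)$ may depend on $K$ and $L$. The symbol $o(1)$ refers to $a_0\to0$, uniformly in time and in the initial neck radius.

\step1 \emph{Setting.} The volume of $G_a$ is $2\omega+O(a_0^{n-1})$. We make it equal to $2\omega$ by a smooth symmetric perturbation of size $O(a_0^{n-1})$ near the poles, continuous in $a$. Let $E_t$ be the classical solution starting from this set; it depends continuously on the initial set \cite{ES}. Let $a(t)$ be its neck radius, $\lambda(t)=\bar H_{E_t}$, and let $c_t=(0,1+g(t))$ be the barycenter of $E^+_t=E_t\cap\{z>0\}$. Put
\[
y=P(E_t)-2(n+1)\omega,\qquad\eps=\|H-\lambda\|_{L^2(\pa E_t)},\qquad\text{so that }y'=-\eps^2.
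\]
Define
\[
(\alpha,r_g)=\begin{cases}\big(g/\log(1/g),\ 1/\log(1/g)\big),&n=2,\\(g,\ g^{1-1/n}),&n\ge3,\end{cases}\qquad\cE=g\alpha^{n-1}.
\]
As $g\to0$,
\begin{equation}\label{scales}
\Psi(\alpha^{n-1})\asymp g,\qquad gr_g^n=o(\alpha^{n-1}),\qquad\cE=o(g^2),\qquad\cE=o(\alpha^{n-1}).
\end{equation}
At $t=0$ we have $g=\gamma+O(a_0^{n-1})$, so $\alpha\asymp a_0$. Moreover $\lambda=n+o(1)$, and $y\le C_K\cE$ by \eqref{J}. Let $[0,T)$ be the maximal interval on which the solution is smooth and embedded and
\begin{equation}\label{regime}
K^{-2}<a/\alpha<K^2,\qquad0<g<2g(0),\qquad y<L\cE,\qquad|\lambda-n|<1,\qquad\bar E_t\subset B_3.
\end{equation}
We shall find an initial neck radius for which $T=\infty$. In Steps 2--6 all times are less than $T$.

\step2 \emph{Shape of the solution.} The isoperimetric deficit of $E_t^+$ is $y/2+\omega_na^n$. Hence this deficit and $|y|$ are $O(\cE)$. For a point $b$ let $\varrho=|x-b|$ and $\mathbf n=(x-b)/\varrho$. The divergence theorem gives
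\begin{equation}\label{calib}
\int_{\pa E^+_t}(1-\nu\cdot\mathbf n)=\frac y2+\omega_na^n+n\int_{E_t^+\Delta B_1(b)}|\varrho^{-1}-1|.
\end{equation}
By the strong isoperimetric inequality \cite[Theorem 1.1]{FJ}, there is $b$ for which both the left side and $|E_t^+\Delta B_1(b)|^2$ are at most $C$ times the deficit. Then $|b-c_t|^2=O(\cE)$. Integrating $\Div((\varrho-1)^2\mathbf n)$ over $E^+_t$ and over $B_1(b)$, and using \eqref{calib}, gives $\int_M(\varrho-1)^2=O(\cE)$. Therefore
\begin{equation}\label{excess}
\int_M|\psi|^2=O(\cE),\qquad\psi:=\nu-(x-c_t).
\end{equation}

In particular, the area measure of $\pa E_t$ is weakly close to that of two tangent unit spheres. Outside $B_{1/10}$, its Gaussian density ratios at a fixed small scale are thus close to $1$, and at $t=0$ this holds at all smaller scales as well. We apply Huisken's monotonicity formula \cite{Hu2} and White's regularity theorem \cite{Wh}: a smooth flow with bounded forcing whose Gaussian ratios are close to $1$ satisfies local curvature bounds. These bounds hold up to $t=0$, since the initial curvature is bounded outside $B_{1/20}$. We conclude that outside $B_{1/5}$ the surface has uniformly bounded curvature and is a graph over the two spheres with $C^1$-norm $o(1)$.

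Let $A$ be the second fundamental form. On $M\cap B_{1/4}$ we apply the maximum principle to
\[
(\pa_t-\Delta)\cos\theta=|A|^2\cos\theta,\qquad(\pa_t-\Delta)\sin\theta=\big(|A|^2-(n-1)r^{-2}\big)\sin\theta.
\]
It shows that the lower sheet is an increasing graph on $[a,1/2]$. It also shows that $\sin\theta$ has a positive lower bound in $M\cap B_{1/4}$ on every bounded time interval on which $a$ has one. On such an interval the neck region is a graph over the $z$-axis with bounded slope, so its curvature is bounded by interior parabolic estimates. The solution therefore stays smooth and embedded as long as $a$ stays away from zero.

\step3 \emph{Height, multiplier and motion of the barycenter.} On the lower sheet $ds\lesssim dr$ wherever $|\psi|\le1/4$. Splitting the arc accordingly, we get from \eqref{excess}, for $a\le r_1\le1/4$,
\begin{equation}\label{line}
\int_{\{r\ge r_1\}}|\psi|\,ds=O\Big(\Big(\cE\int_{r_1}^1r^{1-n}dr\Big)^{1/2}+\cE r_1^{1-n}\Big).
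\end{equation}
This is $O(g)$ for $r_1=a$ and $o(g)$ for $r_1\asymp r_g$. On the lower sheet $|u_r-u_0'|\,dr\lesssim|\psi|\,ds$. By \eqref{excess}, $u=u_0+g+O(\cE^{1/2})$ at some point of $[1/4,1/2]$. Hence
\begin{equation}\label{outer}
u(r_1)=u_0(r_1)+(1+o(1))g\qquad\text{for }r_1\asymp r_g.
\end{equation}

Let $\theta_0$ be the angle between $x-c_t$ and the negative $z$-direction. Then $|\theta-\theta_0|+|\theta_0'-1|\lesssim|\psi|$ and
\[
H-n=(\theta-\theta_0)'+(\theta_0'-1)+(n-1)(\sin\theta-r)/r.
\]
Integrate this against $r^{n-1}ds$, treating the first term by parts. With \eqref{line} we obtain
\begin{equation}\label{lambda}
|\lambda-n|\lesssim a^{n-1}+\int_{\{r\ge a\}}|\psi|\,ds=O(g).
\end{equation}

Next, $\int_M(\lambda-H)=0$, so
\[
\omega g'=\int_M(\lambda-H)(z-1-g)=\int_M(\lambda-H)\nu_z+O(\eps\cE^{1/2}).
\]
By \eqref{flux}, the last integral equals $-\omega_n(na^{n-1}-\lambda a^n)$. Using $\eps\cE^{1/2}\le\eps^2+\cE$ and $y'=-\eps^2$, we find $C_1=C_1(K,L)$ such that
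\begin{equation}\label{slow}
(g-C_1y)'\ge-C_1\alpha^{n-1},\qquad(g+C_1y)'\le-\alpha^{n-1}/C_1.
\end{equation}
Here $g\pm C_1y=(1+o(1))g$ and $\alpha^{n-1}=o(g)$. Thus, for $t_1\le t$,
\begin{equation}\label{var}
(1-o(1))e^{-o(1)(t-t_1)}g(t_1)\le g(t)\le(1+o(1))g(t_1).
\end{equation}

\step4 \emph{Calm times.} Since $y'=-\eps^2$ and $|y|=O(\cE)$, there is $L'=L'(K,L)\ge L$ such that every unit interval in $[0,T)$ contains a time with $\eps^2\le L'\cE$. We call such a time calm.

At a calm time, Theorem \ref{thmalex}(i) and \eqref{lambda} give $|\lambda-n|\lesssim\eps$, so $\|H-n\|_{L^2}\lesssim\eps$. By \eqref{flux} and the Cauchy--Schwarz inequality, $|\Phi-\Phi(a)|\lesssim\eps r^{n/2}$ on the lower sheet and $|\Phi|\lesssim\eps r^{n/2}$ on the rest of $M$. In particular, by \eqref{scales},
\begin{equation}\label{calm}
\Phi=(1+o(1))a^{n-1}\qquad\text{on }[a,r_g].
\end{equation}
The part $r\le2a$ of the lower sheet has length $l\le a+u(2a)$. Integrating $H=\theta'+(n-1)\sin\theta/r$ over it gives
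\[
u(2a)/a\lesssim1+l+\eps(la^{1-n})^{1/2}\le1+o(1)(1+l/a).
\]
Thus $u(2a)\lesssim a$. Now \eqref{height} and \eqref{outer} give $g\asymp\Psi(a^{n-1})$, that is,
\begin{equation}\label{calm2}
a\asymp\alpha\quad\text{at calm times, with dimensional constants.}
\end{equation}

We next bound $y$ at a calm time. The radial component of $\nu-x$ is $\Phi r^{1-n}$, and
\[
|(\nu-x)'|=|\theta'-1|\le|H-n|+(n-1)|\Phi|r^{-n}.
\]
Let $M'$ be $M$ without the part $r\le2a$ of the lower sheet, which has area at most $Ca^n$. On $M'\cap\{r\le1/4\}$ we have $ds\asymp|dr|$. Hardy's and Poincar\'e's inequalities for the vertical component give a point $b$ on the axis with
\[
\int_{M'}|\nu-(x-b)|^2\lesssim\int_{M'}\big(|H-n|^2+\Phi^2r^{2-2n}\big)\lesssim\eps^2+a^{2n-2}\int_a^1r^{1-n}dr.
\]
By \eqref{calib}, $y\le C\eps^2+C_K\cE$. At times that are not calm, $y\le L\cE\le\eps^2$. Hence $y'\le-cy+C_K\cE$ at all times. Gronwall's lemma and \eqref{var} give $y\le C_K'\cE$, with $C'_K$ independent of $L$. We fix $L=2C_K'$.

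Suppose that $T<\infty$. By \eqref{var}, $g$ and $a$ stay away from zero, so the solution extends past $T$. Steps 2--4 improve all the conditions in \eqref{regime} except the first. Therefore
\begin{equation}\label{exit}
T<\infty\quad\Longrightarrow\quad a/\alpha\in\{K^{-2},K^2\}\ \text{ at time }T.
\end{equation}

\step5 \emph{Barriers.} Let $t_1$ be a calm time or $0$. Put $g_1=g(t_1)$ and $r_1=r_{g_1}$. Put $\alpha_1=\alpha(t_1)$ if $t_1>0$, and $\alpha_1=a_0$ if $t_1=0$. On $I=[t_1,t_1+3]\cap[0,T)$ we have $|\lambda-n|\le\kappa/2$, where $\kappa$ is a fixed multiple of $g_1$ depending on $K$.

For $\sigma=\pm1$ and $b=K^{-\sigma}\alpha_1$, let $D_b$ be the symmetric set whose lower sheet $u_b$ starts vertically at $(b,0)$ and solves the ordinary differential equation
\[
H=n+\sigma\kappa\big(\Lambda(1+r)\cos\theta-1\big).
\]
Here $\Lambda$ is a large dimensional constant. Scaled by $1/b$, the solution converges smoothly on compact sets to the catenoid. By \eqref{flux} and \eqref{scales} it remains a graph up to $r_1$, with flux $\Phi_b=(1+o(1))b^{n-1}$ and $d\Phi_b/dr=O(g_1r^{n-1})$. So \eqref{height} applies to it.

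Fix a small dimensional $\eta>0$, before $\Lambda$. Then $\cos\theta\ge c\eta$ for $z\ge\eta b/2$. The function $Q=(H_{D_b}-\lambda)/\cos\theta$ satisfies
\[
\sigma Q=\Lambda\kappa(1+r)-\frac{\kappa+\sigma(\lambda-n)}{\cos\theta},
\]
and the last numerator lies in $[\kappa/2,3\kappa/2]$. If $\theta'\le0$, the last term does not decrease $\sigma Q_r$. If $\theta'>0$, then $\theta'\lesssim1$ and $\sin\theta\lesssim r_1$, so its derivative is $o(\kappa)$. Hence, for large $\Lambda$,
\begin{equation}\label{Q}
\sigma Q_r>0\ \text{ on }(b,r_1],\qquad\sigma Q>0\ \text{ where }u_b\ge\eta b/2.
\end{equation}

To correct the sign of $Q$ at the neck, write $\pa D_b$ there as a graph $r=R(z)$. Replace $R$ by $R+\sigma\kappa(\eta b)^2\beta(z/\eta b)$, where $\beta\ge0$ is a fixed even smooth function supported in $(-1,1)$ with $\beta''\le-4$ on $[-1/2,1/2]$. This changes $\sigma H$ by $-\kappa\beta''$, up to an error $C\eta^2\kappa$. For large $\Lambda$ the new set $D_b'$ therefore satisfies
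\[
\sigma(H_{D'_b}-\lambda)>0\qquad\text{everywhere in }\{r\le r_1\},\text{ at all times in }I.
\]
It contains $D_b$ if $\sigma=1$, it is contained in $D_b$ if $\sigma=-1$, and its neck radius is $(1+o(1))b$. For $\sigma=1$ we define $D_{2b}$ and $D'_{2b}$ in the same way.

\step6 \emph{Trapping.} We claim that if $a=b$ at some time in $I$, then at all later times in $I$
\begin{equation}\label{trap}
a\le3b\quad\text{if }\sigma=1,\qquad a\ge b/2\quad\text{if }\sigma=-1.
\end{equation}
Let $v=\sigma(u-u_b)$ on $[\max\{a,b\},r_1]$. Let $m=g_1/2$ if $\sigma=1$, and $m=\eta b$ if $\sigma=-1$. By \eqref{height} and \eqref{outer}, $v(r_1,t)>m$ on $I$ when $K$ is large.

At time $t_1$ we have $\sigma(a-b)\ge0$ and $v_r>0$, the latter being equivalent to $\sigma(\Phi-\Phi_b)>0$. At a calm time this follows from \eqref{calm} and \eqref{calm2}. At $t_1=0$ it is immediate if $a_0/2\le a\le2a_0$. For the other values of $a$, note that $\sigma(\Phi-\Phi_b)\ge0$ at the left endpoint, where one of the two arcs is vertical. The function $\ell$ is monotone, with $|\ell'|\ge1/4$ on $[a,a+a_0]$. On the other hand, $\Phi_b$ varies by $o(a_0^{n-1})$ in total and has derivative $o(a_0^{n-2})$ for $r=O(a_0)$. If $\sigma(a_0-a)>0$, the difference $\sigma(\Phi-\Phi_b)$ therefore becomes and stays positive. If $\sigma(a_0-a)<0$, it is positive because $\ell$ lies between $a$ and $a_0$.

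Let $t_2$ be the first time in $I$ at which either $a=b$, or $\sigma=1$, $a\le2b$ and $v(2b,t_2)\ge m$. We show that before $t_2$
\begin{equation}\label{mono}
v_r>0\quad\text{wherever }v\le m.
\end{equation}
At the left endpoint $v_r=+\infty$, and at the right endpoint $v>m$. So at a first time of failure there is an interior point with $v\le m$ and $v_r=0$, while $v_r\ge0$ on $\{v<m\}$. In particular $\min\{v,m\}$ is nondecreasing in $r$.

If $v=m$ at this point, then $u_b\ge\eta b$ there. Indeed, for $\sigma=-1$ we have $u_b\ge v$, and for $\sigma=1$ the definition of $t_2$ forces $r>2b$. In this case $\sigma Q>0$ by \eqref{Q}. The lower sheet satisfies
\[
u_t=\frac{u_{rr}}{1+u_r^2}+\frac{n-1}ru_r-\lambda\sqrt{1+u_r^2}.
\]
Hence at our point
\[
v_t=\sigma Q+\frac{v_{rr}}{1+u_r^2},\qquad\text{and, if }v_{rr}=0,\qquad v_{rt}=\sigma Q_r+\frac{v_{rrr}}{1+u_r^2}.
\]
There are three cases.
\begin{itemize}
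\item If $v_{rr}<0$, or $v_{rr}=0>v_{rrr}$, then $v<m$ and $v_r<0$ just to the right. This is impossible.
\item If $v_{rr}>0$, then $v=m$ and $v_t>0$. Slightly earlier $v$ had a local minimum below $m$, contrary to \eqref{mono}.
\item If $v_{rr}=0\le v_{rrr}$, then $v_{rt}>0$, and either $v<m$ or $v_t>0$. Slightly earlier $v<m$ and $v_r<0$ at this point, again contrary to \eqref{mono}.
\end{itemize}
This proves \eqref{mono}, so $\min\{v,m\}$ is nondecreasing at time $t_2$.

If $a(t_2)=b$, it follows that $v\ge0$. In the cylinder $\{r\le r_1,\ |z|\le1/2\}$ we then have $E_{t_2}\subset D_b'$ if $\sigma=1$, and $E_{t_2}\supset D_b'$ if $\sigma=-1$. In the other case $v\ge g_1/2$ on $[2b,r_1]$, and \eqref{height} gives $E_{t_2}\subset D'_{2b}$ in the cylinder. By \eqref{outer} the order on $\{r=r_1\}$ is strict throughout $I$. The barriers are strict, so the comparison principle preserves the inclusion. This proves \eqref{trap}.

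\step7 \emph{Shooting.} For $\sigma=\pm1$, let $\mathcal A_\sigma$ be the set of initial radii in $[a_0/K,Ka_0]$ for which $T<\infty$ and $a/\alpha=K^{-2\sigma}$ at time $T$. These two sets are disjoint.

Suppose that $(a/\alpha)^\sigma<K^{-3/2}$ at some time $t<T$. Choose $t_1\in[t-1,t]$ calm or equal to $0$. Since $K$ is large, the neck radius has reached $b$ in $[t_1,t]$. By \eqref{trap} and \eqref{calm2} there is no calm time in $[t,t+1]\cap[0,T)$. Hence $T\le t+1$, and by \eqref{exit} and \eqref{trap} the initial radius belongs to $\mathcal A_\sigma$.

Continuous dependence now shows that both sets are relatively open. The same argument with $t_1=0$ shows that $K^{-\sigma}a_0\in\mathcal A_\sigma$. Since an interval is connected, some initial radius belongs to neither set. For it $T=\infty$ by \eqref{exit}.

For this solution, \eqref{slow} gives $g\to0$ and
\[
g(t)\ge c\,e^{-C\sqrt t}\quad(n=2),\qquad g(t)\ge c\,t^{-1/(n-2)}\quad(n\ge3)
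\]
for $t\ge1$, with constants depending on the solution. By Step 2, $E_t$ converges to $F=B_1(e_{n+1})\cup B_1(-e_{n+1})$. Finally, $\omega g=\int_{E_t^+}z\,dx-\int_{B_1(e_{n+1})}z\,dx\le3|E_t\Delta F|$.
\end{proof}

\end{document}
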